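# A linear classification of p-divisible groups and of their level m strata

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that an $F$-crystal $(M,\phi)$ of rank $r$ over $k$ is determined up to isomorphism by the *linear* relative position of the lattices $M,\phi(M),\ldots,\phi^{r^2+1}(M)$. More generally, the isomorphism classes of $p$-divisible groups, of truncated Barsotti–Tate groups of any level $m$, and of finite commutative $p$-group schemes over $k$ correspond bijectively to those of the periodic linear representations of a finite quiver with relations. The length of the quiver is independent of $p$ and $m$, and its order of growth is optimal. As a consequence, the dimension of a single level $m$ stratum of a suitable product $D\times E$ determines $D[p^m]$. Over finite fields, geometric isomorphism of truncated Barsotti–Tate groups is decidable in deterministic polynomial time.

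## 1. Introduction

Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. We write $W$ for the Witt ring of $k$, $W_m$ for $W/p^mW$, $B(k)$ for $W[1/p]$, and $\sigma$ for the Frobenius automorphism of each of these rings.

Consider a $p$-divisible group $D$ over $k$ of codimension $c>0$ and dimension $d>0$. In the base of a versal family of dimension $cd$ that contains $D$, Vasiu [Va2] defines the *level $m$ stratum* $\mathfrak s_D(m)$. It is the locus where the $p^m$-torsion is geometrically isomorphic to $D[p^m]$. He proves that it is regular of pure dimension $cd-\gamma_D(m)$, where
$$\gamma_D(m):=\dim \mathbf{Aut}(D[p^m]).$$

For $m=1$ these are the Ekedahl–Oort strata, and the words of Kraft [Kr] index them. For $m\gg0$ they are Oort's central leaves [Oo2], and indexing them amounts to classifying $p$-divisible groups up to isomorphism. For $m\ge2$ the strata move in continuous families in general, and they have been described as orbits of a Frobenius-twisted group action.

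The goal of this paper is to remove the Frobenius twist at all levels. We show that every level $m$ stratum is indexed by the isomorphism class of a finite diagram of linear maps, and we determine which diagrams occur.

**1.1. Definition. (a)** A *$\sigma$-module* is a finitely generated $W$-module $M$ with a $\sigma$-linear endomorphism $\phi$ and a $\sigma^{-1}$-linear endomorphism $\vartheta$. We put $r(M):=\dim_k M/pM$. We call $M$ a *Dieudonné module* if $\phi\vartheta=\vartheta\phi=p$. An *$F$-crystal* is a free $W$-module of finite rank with an injective $\sigma$-linear endomorphism $\phi$. We view it as a $\sigma$-module with $\vartheta=0$.

**(b)** An *$n$-chain* $X$ is a diagram
$$X_0\rightleftarrows X_1\rightleftarrows\cdots\rightleftarrows X_n$$
of finitely generated $W$-modules and $W$-*linear* maps $x_i:X_i\to X_{i+1}$ and $y_i:X_{i+1}\to X_i$. It is a *Dieudonné chain* if $x_iy_i=p$ and $y_ix_i=p$ for all $i$. Morphisms of chains are tuples of $W$-linear maps that commute with all arrows.

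**(c)** For a $W$-module $N$, let $N^{[i]}$ be the group $N$ on which $a\in W$ acts as $\sigma^i(a)$. The *linearization* $L_n(M)$ of a $\sigma$-module $M$ is the $n$-chain with
$$X_i=M^{[i]},\qquad x_i=\phi,\qquad y_i=\vartheta.$$

**(d)** An $n$-chain $X$ is *periodic* if the two $(n-1)$-chains $X_1\rightleftarrows\cdots\rightleftarrows X_n$ and $X_0^{[1]}\rightleftarrows\cdots\rightleftarrows X_{n-1}^{[1]}$ are isomorphic. No isomorphism is chosen, so periodicity is a property of the isomorphism class of $X$.

**1.2. Basic Theorem.** *Let $r\ge1$ and $n\ge r^2+1$. Then the following five properties hold:*

**(a)** *The functor $L_n$ induces a bijection from the isomorphism classes of $\sigma$-modules with $r(M)\le r$ onto the isomorphism classes of periodic $n$-chains with $\dim_k X_0/pX_0\le r$. Dieudonné modules correspond to Dieudonné chains.*

**(b)** *Two $F$-crystals $(M,\phi)$ and $(M',\phi')$ of rank $r$ are isomorphic if and only if there is a $W$-linear isomorphism $g:M\to M'$ with*
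$$g(\phi^i(M))=\phi'^{\,i}(M')\qquad\text{for }0\le i\le n.$$
*A sequence of lattices $M_0\supseteq\cdots\supseteq M_n$ in $B(k)^r$ comes from an $F$-crystal if and only if $(M_1,\ldots,M_n)$ and $(\sigma M_0,\ldots,\sigma M_{n-1})$ lie in the same $\mathbf{GL}_r(B(k))$-orbit.*

**(c)** *The quadratic growth of $n$ is necessary. For coprime positive integers $a,b$ there are two non-isomorphic supersingular $p$-divisible groups of height $2a+2b$ whose Dieudonné modules have isomorphic $(2ab-1)$-chains.*

**(d)** *Let $D$ have height $c+d=r$, let $M$ be the Dieudonné module of $D[p^m]$, and let $\ell_j$ be the length of the $W$-module $\mathrm{End}(L_j(M))$. Then*
$$\gamma_D(m)=\ell_n-\ell_{n-1}\qquad\text{and}\qquad \dim\mathfrak s_D(m)=cd-\ell_n+\ell_{n-1}.$$

**(e)** *For every $D$ and $m$ there is a $p$-divisible group $E$ over $k$ such that, for all $D'$ of codimension $c$ and dimension $d$ over $k$,*
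$$D'[p^m]\cong D[p^m]\iff \gamma_{D'\times E}(m)=\gamma_{D\times E}(m).$$

By Dieudonné theory, part (a) classifies the following objects by periodic Dieudonné chains:

- finite commutative $p$-group schemes, when $X_0$ has finite length;
- $p$-divisible groups, when $X_0$ is free over $W$;
- truncated Barsotti–Tate groups of level $m$, when $X_0$ is free over $W_m$ and, if $m=1$, also $\mathrm{Ker}(x_0)=\mathrm{Im}(y_0)$.

Some finite truncation of $D$ determines $D$ (see [Tr] or Example 4.3). Thus part (e) gives:

**1.2.1. Corollary.** *Two $p$-divisible groups $D,D'$ over $k$ of the same codimension and dimension are isomorphic if and only if $\dim\mathfrak s_{D\times E}(m)=\dim\mathfrak s_{D'\times E}(m)$ for all $E$ and all $m$.*

This contrasts with Traverso's formula [Va2, Thm. 1.2 (f)]. For fixed $E$ and $m\gg0$, that formula shows that these dimensions depend only on Newton polygons.

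**1.3. On literature.** Dieudonné and Manin classified $p$-divisible groups up to isogeny. Manin [Ma] also parametrized the members of an isogeny class by algebraic varieties, up to finite groups. Katz [Ka] recovers the Newton polygon from the relative positions of the pairs $(M,\phi^i(M))$. Theorem 1.2 (b) says that the *joint* position of boundedly many of these lattices recovers the crystal itself. The truncation theorems of [Tr], [Va1], and [LNV] reduce the classification to a finite level, where it is still a semilinear problem.

For Dieudonné modules killed by $p$, Theorem 1.2 (a) is a reformulation of the classification of Gelfand–Ponomarev and Kraft ([GP], [Kr]; see also [BC] and [MY]). The canonical filtrations of [Oo1] and [MW] are other linear invariants that are complete at level $1$. We have not found Theorem 1.2 at higher levels in the literature.

Several ideas that we use come from elsewhere.

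- Passing from $M$ to $L_n(M)$ is a semilinear form of the covering technique of representation theory [Ga]. See [DD] for a related use of Frobenius twists.
- Dieudonné chains are segments of gauges in the sense of [FJ]. A $\varphi$-gauge of [FJ] carries a semilinear gluing isomorphism, whereas our chains carry none.
- The argument with two dense images in Subsection 3.1 is modelled on the proof of Lang's theorem [La].
- Part (e) uses Auslander's theorem that lengths of Hom modules determine modules over an Artin algebra [ARS, Ch. VI, Sect. 4].
- Lemma 2.4 is due to Gabber and Vasiu [GV]. We include a proof.

The main new ingredient is Proposition 2.2.

The classification is by linear isomorphism classes, and we give no list of normal forms for $m\ge2$. We do not determine the closure relations between strata (see Remark 4.4), and we do not treat polarizations.

**1.4. On contents.** Section 2 compares semilinear homomorphisms with morphisms of chains. Section 3 proves the Basic Theorem. Section 4 contains an application to perfect and finite fields, and two examples.

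## 2. Morphisms of linearizations

**2.1. Conventions.** We work with perfections of varieties over $k$. Their topology, dimension theory, and constructible sets are the usual ones.

A $W$-module $N$ of finite length is a sum of modules $W_j$. It is therefore the group of $k$-points of a connected perfect algebraic group of dimension $\mathrm{length}(N)$. All $W$-bilinear maps and all $\sigma^i$-linear maps, with $i\in\mathbb Z$, are morphisms. In particular, $N$ and $N^{[i]}$ are the same algebraic group.

Let $M,M'$ be $\sigma$-modules and put $H:=\mathrm{Hom}_W(M,M')$. We reserve $\mathrm{Hom}(M,M')$ for the maps that commute with $\phi$ and $\vartheta$. Consider the additive group
$$C:=\{(f,f')\in H\times H\mid f'\phi=\phi'f,\ \ f\vartheta=\vartheta'f'\}.$$
Semilinearity gives
$$(f,f')\in C,\ a\in W\ \Longrightarrow\ (af,\sigma(a)f')\in C.\tag{1}$$
The morphisms $L_n(M)\to L_n(M')$ form the $W$-module
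$$\mathcal H_n(M,M')=\{(f_0,\ldots,f_n)\mid (f_i,f_{i+1})\in C\text{ for }0\le i<n\}\subseteq\bigoplus_{i=0}^nH^{[i]}.$$

If $M$ and $M'$ have finite length, we put
$$\ell_n(M,M'):=\mathrm{length}\,\mathcal H_n(M,M'),\qquad h(M,M'):=\dim\mathrm{Hom}(M,M').$$

**2.2. Proposition.** *If $n\ge r(M)r(M')+1$, then there is an exact sequence of abelian groups*
$$0\to\mathrm{Hom}(M,M')\to\mathcal H_n(M,M')\xrightarrow{\ \partial\ }\mathcal H_{n-1}(M,M')\to0,$$
*where $\partial(f_0,\ldots,f_n)=(f_0-f_1,\ldots,f_{n-1}-f_n)$.*

*Proof:* The kernel of $\partial$ consists of the constant tuples, so it is $\mathrm{Hom}(M,M')$. To prove surjectivity, let $(g_0,\ldots,g_{n-1})\in\mathcal H_{n-1}(M,M')$. We first show that $g_0$ belongs to the subgroup
$$\Delta:=\{f-f'\mid(f,f')\in C\}\subseteq H.$$

By (1) we have $ag_i\equiv\sigma^{-1}(a)g_{i-1}$ modulo $\Delta$ for all $a\in W$ and $i\ge1$. Hence
$$ag_i\equiv\sigma^{-i}(a)g_0\pmod\Delta.\tag{2}$$

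Put $N:=r(M)r(M')\le n-1$. As $H$ embeds in $(M')^{r(M)}$, every submodule of $H$ is generated by $N$ elements. Apply Nakayama's lemma to the span of $g_0,\ldots,g_N$. It yields a relation $\sum_{i=0}^Nc_ig_i=0$ in which some $c_i\in W$ is a unit. Multiplying this relation by $a$ and using (2), we get
$$\Psi(a)g_0\in\Delta\quad\text{for all }a\in W,\qquad\text{where }\Psi(a):=\sum_{i=0}^N\sigma^{-i}(ac_i).$$

The map $\Psi:W\to W$ is $\mathbb Z_p$-linear. Modulo $p$, the map $\sigma^N\Psi$ is a non-zero additive polynomial, so it is surjective on $k$. As $W$ is complete, $\Psi$ is surjective. Choosing $a$ with $\Psi(a)=1$ gives $g_0\in\Delta$.

Write $g_0=f_0-f_1$ with $(f_0,f_1)\in C$, and define $f_{i+1}:=f_i-g_i$ for $1\le i<n$. By induction,
$$(f_i,f_{i+1})=(f_{i-1},f_i)-(g_{i-1},g_i)\in C.$$
Thus $(f_0,\ldots,f_n)\in\mathcal H_n(M,M')$, and $\partial$ maps it to $(g_0,\ldots,g_{n-1})$. $\square$

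In the finite length case, $\partial$ is a homomorphism of perfect algebraic groups. Taking dimensions gives:

**2.3. Corollary.** *If $M,M'$ have finite length and $n\ge r(M)r(M')+1$, then*
$$h(M,M')=\ell_n(M,M')-\ell_{n-1}(M,M').$$
*In particular, $h(M,M')=\lim_{n\to\infty}\ell_n(M,M')/n$.*

**2.4. Lemma.** *Let $M,M'$ be Dieudonné modules that are free over $W$, and let $\bar M,\bar M'$ be their reductions modulo $p^m$. Then $h(\bar M,\bar M')=h(\bar M',\bar M)$.*

*Proof:* Let $\phi$ act on $H[1/p]$ by $\phi(f)=\phi'f\phi^{-1}$. Choose a decomposition $M=U\oplus V$ with $\phi(M)=U\oplus pV$, and a similar one for $M'$. Comparing the four matrix blocks, we find
$$H+\phi(H)=\{e\in H[1/p]\mid e(\phi(M))\subseteq M',\ e(pM)\subseteq\phi'(M')\}.$$
Hence $f,f'\in H$ satisfy $f'\phi\equiv\phi'f$ and $f\vartheta\equiv\vartheta'f'$ modulo $p^m$ if and only if $f'-\phi(f)\in p^m(H+\phi(H))$.

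Put $H_i:=\phi^{-i}(H)$. The map $\phi^{-i}:H^{[i]}\to H_i$ is a linear isomorphism. Thus $\mathcal H_n(\bar M,\bar M')$ is the kernel of the reduction modulo $p^m$ of
$$\delta:\bigoplus_{i=0}^nH_i\to\bigoplus_{i=0}^{n-1}(H_i+H_{i+1}),\qquad (v_i)\mapsto(v_{i+1}-v_i).$$
Consider also the map
$$\epsilon:\bigoplus_{i=0}^{n-1}(H_i\cap H_{i+1})\to\bigoplus_{i=0}^nH_i$$
that sends $w\in H_i\cap H_{i+1}$ to $(-w,w)\in H_i\oplus H_{i+1}$.

The module $H_i+H_{i+1}$ is the quotient of $H_i\oplus H_{i+1}$ by this copy of $H_i\cap H_{i+1}$. Therefore $\mathrm{Coker}(\delta)$ is the quotient of $\mathrm{Coker}(\epsilon)$ by the images of $H_0$ and $H_n$. Moreover, the ranks of the source and target of $\delta$ differ by $\mathrm{rank}(H)$. So, with error terms bounded independently of $n$,
$$\ell_n(\bar M,\bar M')=\mathrm{length}\,\mathrm{Coker}(\delta\otimes W_m)+O(1)=\mathrm{length}\,\mathrm{Coker}(\epsilon\otimes W_m)+O(1).$$

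Under the trace pairing, $\epsilon$ is the transpose of the map $\delta$ of the pair $(M',M)$. The last length is therefore $\ell_n(\bar M',\bar M)$. Now divide by $n$ and apply Corollary 2.3. $\square$

## 3. The proof of the Basic Theorem

**3.1. Proof of 1.2 (a).** Every chain $L_n(M)$ is periodic, by means of the identity maps. We prove injectivity in two steps, and then surjectivity.

**3.1.1. Injectivity in finite length.** Fix $M$ of finite length with $r(M)\le r$. Put $\ell_j:=\ell_j(M,M)$ and $\mathcal T:=\mathcal H_{n-1}(M,M)$. The variety $\mathcal T$ is irreducible of dimension $\ell_{n-1}$.

Let $M'$ be any $\sigma$-module with $L_n(M')\cong L_n(M)$. Then $\ell_j(M',M')=\ell_j$ for $j\le n$. The group $\mathrm{Aut}(M')$ is a non-empty open subset of the algebraic group $\mathrm{End}(M')$. Hence Corollary 2.3 gives
$$\dim\mathrm{Aut}(M')=\ell_n-\ell_{n-1}.\tag{3}$$

The isomorphisms $L_n(M)\to L_n(M')$ form a non-empty open subset $I(M')$ of $\mathcal H_n(M,M')$, of dimension $\ell_n$. For $u\in I(M')$, both $(u_0,\ldots,u_{n-1})$ and $(u_1,\ldots,u_n)$ are isomorphisms $L_{n-1}(M)\to L_{n-1}(M')$. We thus get a morphism
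$$\lambda_{M'}:I(M')\to\mathcal T,\qquad u\mapsto(u_1^{-1}u_0,\ldots,u_n^{-1}u_{n-1}).$$

Let $M''$ be a second such $\sigma$-module, and let $u\in I(M')$ and $v\in I(M'')$. Then
$$\lambda_{M'}(u)=\lambda_{M''}(v)\iff v_0u_0^{-1}=v_1u_1^{-1}=\cdots=v_nu_n^{-1}.\tag{4}$$
When (4) holds, $vu^{-1}$ is a constant isomorphism of chains. It is therefore an isomorphism $M'\to M''$ of $\sigma$-modules.

Take $M''=M'$ in (4). It shows that the non-empty fibres of $\lambda_{M'}$ are the orbits of the free action of $\mathrm{Aut}(M')$. By (3), the image of $\lambda_{M'}$ is a constructible set of dimension $\ell_{n-1}$. So it contains a dense open subset of $\mathcal T$.

This holds for every such $M'$, including $M$ itself. Hence the images of $\lambda_{M'}$ and $\lambda_M$ meet, and (4) gives $M'\cong M$.

**3.1.2. Injectivity in general.** Suppose $L_n(M)\cong L_n(M')$. By 3.1.1, the set $J_m$ of isomorphisms $M/p^mM\to M'/p^mM'$ is non-empty for every $m$.

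For $m'\ge m$, the image of $J_{m'}$ in $J_m$ is a coset of the image of $\mathrm{Aut}(M/p^{m'}M)\to\mathrm{Aut}(M/p^mM)$. It is therefore closed. These images decrease with $m'$, so they stabilize. By the Mittag-Leffler condition, $\varprojlim J_m$ is non-empty. Hence $M\cong M'$.

**3.1.3. Surjectivity.** Let $X$ be periodic. Then there are $\sigma^{-1}$-linear bijections $\theta_i:X_i\to X_{i+1}$, for $0\le i<n$, such that
$$\theta_{i+1}x_i=x_{i+1}\theta_i,\qquad\theta_iy_i=y_{i+1}\theta_{i+1}\qquad(0\le i\le n-2).\tag{5}$$
Define a $\sigma$-module by
$$M:=X_0,\qquad\phi:=\theta_0^{-1}x_0,\qquad\vartheta:=y_0\theta_0.$$

The maps $u_i:=\theta_{i-1}\cdots\theta_0:M^{[i]}\to X_i$ are linear isomorphisms. Repeated use of (5) gives $x_iu_i=u_{i+1}\phi$ and $y_iu_{i+1}=u_i\vartheta$. Thus $L_n(M)\cong X$. By definition, $M$ is a Dieudonné module if and only if $L_n(M)$ is a Dieudonné chain. $\square$

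**3.2. Proof of 1.2 (b).** An isomorphism of $F$-crystals is a map $g$ of the required kind. Conversely, given $g$, put
$$f_i:=\phi'^{\,-(n-i)}\,g\,\phi^{\,n-i}\qquad(0\le i\le n).\tag{6}$$
Each $f_i$ is a $W$-linear isomorphism $M\to M'$, and $f_{i+1}\phi=\phi'f_i$. So $L_n(M)\cong L_n(M')$, and (a) applies.

For the second assertion, a bijective $\sigma$-linear map of $B(k)^r$ has the form $b\sigma$ with $b\in\mathbf{GL}_r(B(k))$. It satisfies $(b\sigma)^i(M_0)=M_i$ for all $i\le n$ exactly when $b(\sigma M_i)=M_{i+1}$ for all $i<n$. $\square$

**3.3. Proof of 1.2 (c).** Put $t:=2ab$. For a condition $Q$, let $[Q]$ be $1$ if $Q$ holds and $0$ otherwise.

Let $N_1$ be the isocrystal with basis $e_0,\ldots,e_{2a-1}$, where $e_{j+2a}=p^ae_j$ and $\phi(e_j)=e_{j+1}$ for $j\in\mathbb Z$. Define $N_2$ and its vectors $e'_j$ in the same way, with $b$ in place of $a$. Both isocrystals have slope $1/2$. Put
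$$\alpha(j):=\lfloor j/2\rfloor-[2a\mid j],\qquad\beta(j):=\lceil j/2\rceil+[2b\mid j].$$

Let $M_1\subset N_1$ be spanned by the $p^{-\alpha(j)}e_j$, and let $M_2\subset N_2$ be spanned by the $p^{-\beta(j)}e'_j$. The successive differences of $\alpha$ and of $\beta$ lie in $\{0,1\}$. Hence $M:=M_1\oplus M_2$ is a Dieudonné module, with $\vartheta=p\phi^{-1}$. It satisfies $\phi^t(M)=p^{ab}M$.

Let $\varepsilon_j:N_2\to N_1$ be the linear map that sends $e'_j$ to $e_j$ and kills $e'_i$ for $i\not\equiv j\pmod{2b}$. Then $\phi(\varepsilon_j)=\varepsilon_{j+1}$ and $\varepsilon_{j+t}=\varepsilon_j$. Put $H:=\mathrm{Hom}_W(M_2,M_1)$. We have $p\varepsilon_j\in H$ if and only if
$$\beta(j)-\alpha(j)=[j\text{ odd}]+[2a\mid j]+[2b\mid j]\le1,$$
that is, if and only if $t\nmid j$. Consequently
$$p\varepsilon_j\in\phi^i(H)\iff j\not\equiv i\pmod t.\tag{7}$$

Choose $z\in W$ with $\sigma^t(z)\not\equiv z\pmod p$. View the $\varepsilon_j$ as endomorphisms of $N_1\oplus N_2$ that vanish on $N_1$, and put
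$$u:=pz\varepsilon_0,\qquad v:=\sum_{j=0}^{t-1}p\sigma^j(z)\varepsilon_j,\qquad M':=(1+u)M.$$
For $0\le i<t$, (7) gives $v-\phi^i(u)\in\phi^i(H)$. Therefore
$$(1+v)\phi^i(M)=(1+\phi^i(u))\phi^i(M)=\phi^i(M').$$

The cases $i=0,1$ show that $pM'\subseteq\phi(M')\subseteq M'$, so $M'$ is a Dieudonné module. Formula (6) with $g=1+v$ then gives $L_{t-1}(M)\cong L_{t-1}(M')$.

On the other hand, $\phi^t(M')=p^{ab}(1+\phi^t(u))M$. By (7),
$$\phi^t(u)-u=p(\sigma^t(z)-z)\varepsilon_0\notin H.$$
So $\phi^t(M')\ne p^{ab}M'$, and $M'$ is not isomorphic to $M$. $\square$

**3.4. Proof of 1.2 (d).** By [Va2, Thm. 2.4 (b)], $\gamma_D(m)$ is the dimension of the automorphism group of the Dieudonné module $M$ of $D[p^m]$. Thus
$$\gamma_D(m)=h(M,M).\tag{8}$$
Corollary 2.3 gives the first formula. The second follows from $\dim\mathfrak s_D(m)=cd-\gamma_D(m)$, which is [Va2, Thm. 1.2 (c)]. $\square$

**3.5. Proof of 1.2 (e).** Let $\mathbb E=W\{\phi,\vartheta\}$ be the Dieudonné ring. It has a left $W$-basis $(\xi_j)_{j\in\mathbb Z}$, where $\xi_j=\phi^j$ for $j\ge0$ and $\xi_j=\vartheta^{-j}$ for $j<0$. We give $\xi_j$ degree $j$.

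Let $N$ be a Dieudonné module of finite length. It is the direct sum of a part on which $\phi$ is bijective, a part on which $\vartheta$ is bijective, and a part $N^\circ$ on which both are nilpotent. For a matrix $A$ over $\mathbb E$ with $s$ columns, put
$$\kappa_A(N):=\dim\{v\in N^s\mid Av=0\}.$$

We first show that finitely many functions $\kappa_A$ recognize a given module. We then realize these functions by $p$-divisible groups.

**3.5.1. Lemma.** *Let $\mathcal C$ be the class of Dieudonné modules $N$ killed by $p^m$ with $r(N)\le r$. For each $N\in\mathcal C$ there are square matrices $A_0,\ldots,A_w$ over $\mathbb E$ with the following property: if $N'\in\mathcal C$ and $\kappa_{A_j}(N')=\kappa_{A_j}(N)$ for all $j$, then $N'\cong N$.*

*Proof:* Dieudonné $n$-chains killed by $p^m$ are the finitely generated modules over a $W_m$-algebra $\Lambda$. This is the path algebra of the quiver of Definition 1.1 (b), modulo the relations $x_iy_i=p$ and $y_ix_i=p$. It is spanned by the $(n+1)^2$ monotone paths, so it is an Artin algebra.

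Each indecomposable summand $U$ of $L_n(N)$ has a left almost split morphism $U\to U'$ [ARS, Ch. V, Sect. 1]. Let $U''$ be its cokernel. For each finitely generated $\Lambda$-module $Y$ we get an exact sequence
$$0\to\mathrm{Hom}(U'',Y)\to\mathrm{Hom}(U',Y)\to\mathrm{Hom}(U,Y)\to\mathrm{Hom}(U,Y)/\mathrm{rad}(U,Y)\to0.$$
The length of the last term is a fixed positive multiple of the multiplicity of $U$ as a direct summand of $Y$.

Let $T$ run through $\Lambda$ and the finitely many modules $U,U',U''$. The lengths of the modules $\mathrm{Hom}(T,Y)$ determine the length of $Y$ and the multiplicity of each $U$ in $Y$. By the Krull–Schmidt theorem, they decide whether $Y\cong L_n(N)$. By Theorem 1.2 (a), for $Y=L_n(N')$ they decide whether $N'\cong N$.

Present $T$ by sums of the projective modules attached to the vertices of the quiver. This identifies $\mathrm{Hom}(T,L_n(N'))$ with the kernel of a matrix $A$ acting on a power of $N'$. The entries of $A$ have the form $a\xi_j$ and do not depend on $N'$. By Subsection 2.1, the length of this kernel is $\kappa_A(N')$.

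Finally, make each $A$ square by adding zero rows or zero columns. This changes $\kappa_A(N')$ by a fixed multiple of $\mathrm{length}(N')$. So it suffices to add to our list the $1\times1$ zero matrix, which records that length. $\square$

**3.5.2. Lemma.** *Let $A$ be a square matrix over $\mathbb E$. There is a Dieudonné module $P$, free of finite rank over $W$, such that*
$$h(P/p^mP,N)=\kappa_A(N^\circ)\qquad\text{for all }N\in\mathcal C.$$

*Proof:* Let $s$ be the size of $A$. Choose $t\ge mr$ such that all degrees occurring in $A$ lie strictly between $-t$ and $t$. Let $\rho_1,\ldots,\rho_s\in\mathbb E^s$ be the rows of $A+(\phi^t+\vartheta^t)I_s$, and put
$$P:=\mathbb E^s\Big/\sum_{l=1}^s\mathbb E\rho_l.$$

Let $e_1,\ldots,e_s$ be the standard basis of $\mathbb E^s$. The submodule of relations is spanned over $W$ by the elements $\xi_i\rho_l$. They have the following form:

- for $i\ge0$, $\xi_i\rho_l$ is $\xi_{i+t}e_l$ plus terms of degrees in $[-t,\,i+t-1]$;
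- for $i<0$, $\xi_i\rho_l$ is $\xi_{i-t}e_l$ plus terms of degrees in $[i-t+1,\,t-1]$.

By triangularity, these elements and the $\xi_je_l$ with $-t\le j<t$ form a $W$-basis of $\mathbb E^s$. So $P$ is free of rank $2ts$.

Since $N$ has length at most $mr$, both $\phi^t$ and $\vartheta^t$ vanish on $N^\circ$. Hence $\mathrm{Hom}(P,N^\circ)$ is the kernel of $A$ on $(N^\circ)^s$.

Now let $N_1$ be one of the other two summands of $N$. An element $(f_0,\ldots,f_j)$ of $\mathcal H_j(P/p^mP,N_1)$ is determined by $f_j$ if $\phi$ is bijective on $N_1$, and by $f_0$ if $\vartheta$ is. Thus $\ell_j(P/p^mP,N_1)$ is bounded in $j$. Corollary 2.3 gives $h(P/p^mP,N_1)=0$. $\square$

**3.5.3. End of the proof of 1.2 (e).** Take $r=c+d$, and let $M$ and $M'$ be the Dieudonné modules of $D[p^m]$ and $D'[p^m]$. Apply Lemma 3.5.1 to $M^\circ$. Let $P_0,\ldots,P_w$ be the modules that Lemma 3.5.2 attaches to the resulting matrices $A_0,\ldots,A_w$.

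The numbers $h(N,N)$ and $2\kappa_{A_j}(N)$ are bounded for $N\in\mathcal C$. Choose an integer $K$ larger than all of them. Let $E$ be the $p$-divisible group with Dieudonné module
$$\bigoplus_{j=0}^wP_j^{\oplus K^{j+1}}.$$
It depends only on $D$ and $m$. From (8) and Lemmas 2.4 and 3.5.2 we get
$$\gamma_{D'\times E}(m)-\gamma_E(m)=\gamma_{D'}(m)+\sum_{j=0}^w2\kappa_{A_j}(M'^\circ)\,K^{j+1}.$$

The right hand side is an expansion in base $K$. So $\gamma_{D'\times E}(m)=\gamma_{D\times E}(m)$ implies $\kappa_{A_j}(M'^\circ)=\kappa_{A_j}(M^\circ)$ for all $j$. Hence $M'^\circ\cong M^\circ$.

The other two summands of $M$ are free over $W_m$, and by Lang's theorem they have bases fixed by $\phi$ and by $\vartheta$, respectively. They are therefore determined by their ranks, which are
$$c-\dim_k(M^\circ/\vartheta M^\circ)\qquad\text{and}\qquad d-\dim_k(M^\circ/\phi M^\circ).$$
The same holds for $M'$. Thus $M'\cong M$. The converse implication is clear. This completes the proof of the Basic Theorem. $\square$

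## 4. Applications and examples

Over a perfect field, two truncated Barsotti–Tate groups in the same stratum may become isomorphic only after a large field extension. Their linearizations need no extension.

**4.1. Corollary.** *Let $k_0$ be a perfect field with algebraic closure $k$. Let $G,G'$ be truncated Barsotti–Tate groups of level $m$ and height $r$ over $k_0$, with Dieudonné modules $M,M'$. Put $n=r^2+1$.*

**(a)** *We have $G_k\cong G'_k$ if and only if $L_n(M)$ and $L_n(M')$ are isomorphic as chains of $W_m(k_0)$-modules.*

**(b)** *Let $k_0=\mathbb F_q$, and let $M,M'$ be given by the matrices of $\phi$ and $\vartheta$ over $W_m(\mathbb F_q)$. A deterministic algorithm decides whether $G_k\cong G'_k$ in time polynomial in $r$, $m$, and $\log q$.*

*Proof:* Linearization commutes with extension of the perfect ground field. By Theorem 1.2 (a), $G_k\cong G'_k$ if and only if the two chains become isomorphic over $W_m(k)$.

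Such an isomorphism is defined over $W_m(k_1)$ for an extension $k_1/k_0$ of some finite degree $e$. Restricting scalars gives $L_n(M)^{\oplus e}\cong L_n(M')^{\oplus e}$ over $W_m(k_0)$. The Krull–Schmidt theorem then gives $L_n(M)\cong L_n(M')$. This proves (a).

For (b), the two chains are finite modules over the finite ring $\Lambda$ of the proof of Lemma 3.5.1, formed over $W_m(\mathbb F_q)$. The ring and the modules can be written down in polynomial time. By [Ci, Cor. 1.2], isomorphism of finite modules over a finite ring is decidable in deterministic polynomial time. $\square$

A $p$-divisible group of codimension $c>0$ and dimension $d>0$ over $k$ is determined by its truncation of level $cd$ [GV]. So Corollary 4.1 (b) also decides geometric isomorphism of $p$-divisible groups over $\mathbb F_q$.

**4.2. Example.** Let $m=1$. Then $\Lambda$ is a string algebra, and by [BR] each indecomposable chain has the following form. It is one-dimensional on an interval of vertices and zero elsewhere, and along each edge of that interval exactly one of $x_i,y_i$ is non-zero.

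The chain of a truncated Barsotti–Tate group of level $1$ and height $r$ is therefore a multiset of $r$ words of length $n$ in two letters. It is periodic when deleting all first letters and deleting all last letters give the same multiset. These words are the segments of length $n$ of Kraft's circular words.

**4.3. Example.** Let $(M,\phi)$ be an $F$-crystal of rank $r$ with $p^aM\subseteq\phi(M)$, and put $n=r^2+1$. Let $g\in\mathbf{GL}(M)$ be congruent to $1$ modulo $p^{an}$.

For $i\le n$, the lattice $\phi^i(M)$ lies between $p^{an}M$ and $M$, so $g$ preserves it. Hence $(g\phi)^i(M)=\phi^i(M)$, and Theorem 1.2 (b) gives $(M,g\phi)\cong(M,\phi)$. This recovers the boundedness theorems of [Tr] and of [Va1] for $\mathbf{GL}_r$, with a non-optimal bound. They were not used in Sections 2 and 3.

**4.4. Remark.** Linearization does not identify specializations of $p$-divisible groups with degenerations of chains. In Subsection 3.3, $M'$ is an extension of $M_2$ by $M_1$. Hence for every $n$ the chain $L_n(M')$ is an extension whose split form is $L_n(M)$, and it degenerates to $L_n(M)$. However, supersingular central leaves have dimension $0$, so the leaf of $M$ does not lie in the closure of the leaf of $M'$.
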